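\documentclass[a4paper,11pt]{article}
\usepackage[scale=0.74]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[parfill]{parskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}_d}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}

\title{The Invariant Measures of the Contact Process\\ between its Two Phase Transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
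\noindent
On the regular tree the contact process has one extremal invariant measure below its first critical value and two above its second. In between it has infinitely many, of which special families were constructed in the 1990s.

\noindent
We determine all of them, at every infection rate strictly between the two critical values. Each one is produced by feeding in infection from the boundary of the tree with a deterministic intensity, which can be any countable sum of measures of finite energy. We also determine exactly when two intensities produce the same invariant measure.
\end{abstract}

\section{Introduction}

Let $\T$ be the regular tree of degree $d\geq3$ with root $o$, and write $b=d-1$. In the contact process each infected vertex recovers at rate $1$ and infects each neighbour at rate $\lambda$. We write $\xi^A_t$ for the infected set at time $t$ when the initial set is $A$. The process is self-dual, so a probability measure $\nu$ on subsets of $\T$ is invariant exactly when its avoidance function $\hat\nu(A)=\nu\{\omega:\omega\cap A=\emptyset\}$ satisfies
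\begin{equation}\label{eq_dual}
\e\,\hat\nu(\xi^A_t)=\hat\nu(A)\qquad\text{for all finite $A$ and all $t\geq0$.}
\end{equation}
Every invariant measure is a mixture of extremal ones, and finding these is one of the first questions to ask of an interacting particle system.

The answer depends on two critical values. Above $\lambda_1$ a finite infection can survive for ever, and above $\lambda_2$ it can return to the root infinitely often. The inequality $\lambda_1<\lambda_2$ is due to \cite{Pem92,Lig96a,Sta96}. We recall what is known about invariant measures in the three phases.

\begin{theorem}[\cite{Pem92,MSZ94,DS95,Zha96}]\label{thm_known}
The contact process on $\T$ has:
\begin{itemize}
\item only the invariant measure $\delta_\emptyset$ if $\lambda\leq\lambda_1$;
\item infinitely many extremal invariant measures if $\lambda_1<\lambda<\lambda_2$;
\item exactly two extremal invariant measures, $\delta_\emptyset$ and the upper invariant measure, if $\lambda>\lambda_2$.
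\end{itemize}
\end{theorem}

Two kinds of example are known in the middle phase. Durrett and Schinazi \cite{DS95} let infection arrive at full strength from a prescribed part of the boundary. Liggett \cite{Lig96b} constructed, for some rates, spherically symmetric measures whose density decays exponentially, and Lalley \cite{Lal99} proved Liggett's conjecture that these exist throughout the phase. An account is in \cite[Part I, Section 4]{Lig99}. To our knowledge the full set of invariant measures has not been identified for any degree or any rate in this phase. That is the problem we solve here.

We rely on the following description of a finite infection. Let $p(n)$ be the probability that $\xi^o$ ever infects a given vertex at distance $n$. It is supermultiplicative, so $\beta=\lim p(n)^{1/n}$ exists and $p(n)\leq\beta^n$.

\begin{theorem}[\cite{LS98,Lal99}]\label{thm_lalley}
If $\lambda_1<\lambda<\lambda_2$ then $b^{-1}<\beta<b^{-1/2}$, and there is $\gamma>0$ such that $\p(o\in\xi^o_t)\leq e^{-\gamma t}$ for all $t\geq0$.
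\end{theorem}

Interest in the second transition has recently been renewed by finite graphs. On the random regular graph, $\lambda_1$ separates logarithmic from exponential extinction times \cite{MV16,LS17}. Fernley \cite{Fer25} showed that $\lambda_2$ can be seen there too, since below it the source of a surviving epidemic stays healthy for a logarithmically long period. See also \cite{FJ26,Fer26} for recent work on the tree. During that healthy period the epidemic has left the neighbourhood of its source, and when it returns it comes from far away. The invariant measures are the stationary ways in which infection can arrive from far away.

\section{Main results}\label{sec_main}

From now on $\lambda_1<\lambda<\lambda_2$. The boundary $\partial\T$ consists of the ends $\zeta=(\zeta_0=o,\zeta_1,\dots)$, and $\partial_x$ is the set of ends through $x$. Write $|\zeta\wedge\zeta'|$ for the number of edges shared by two ends. The \emph{energy} of a measure $\mu$ on $\partial\T$ is
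\[
\cE(\mu)=\iint\beta^{-|\zeta\wedge\zeta'|}\mu({\rm d}\zeta)\mu({\rm d}\zeta')
=\mu(\partial\T)^2+(1-\beta)\sum_{x\neq o}\beta^{-|x|}\mu(\partial_x)^2 .
\]
Let $\cM$ be the class of countable sums of measures of finite energy. Its members may be infinite, and need not be $\sigma$-finite. We measure how much of $\mu$ an infection reaches by
\[
Y_n^\mu(\xi)=\frac1{p(n)}\sum_{|x|=n}\mu(\partial_x)\,\one\{\xi\text{ visits }x\}.
\]

\begin{proposition}\label{prop_limit}
If $\mu$ has finite energy and $A$ is finite, then $Y^\mu_n(\xi^A)$ converges in $L^1$ to a limit $Z_\mu(\xi^A)$. For $\mu=\sum_i\mu_i\in\cM$, the sum $Z_\mu:=\sum_iZ_{\mu_i}\in[0,\infty]$ does not depend on the decomposition.
\end{proposition}

\begin{theorem}\label{thm_main}
Let $d\geq3$ and $\lambda_1<\lambda<\lambda_2$. For each $\mu\in\cM$ there is a unique probability measure $\nu_\mu$ with
\[
\hat\nu_\mu(A)=\e\exp\big(-Z_\mu(\xi^A)\big)\qquad\text{for all finite }A.
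\]
The extremal invariant measures of the contact process on $\T$ are exactly the measures $\nu_\mu$, $\mu\in\cM$.
\end{theorem}

Different intensities can give the same measure, because adding infection has no effect at ends which are already saturated. To make this precise, put
\[
\kappa_x(\mu)=\beta^{-|x|}\sup\big\{\rho(\partial_x):\ \rho\leq\mu|_{\partial_x},\ \cE(\rho)\leq\rho(\partial_x)<\infty\big\},
\qquad
\cS(\mu)=\Big\{\zeta:\sum_{n\geq1}\kappa_{\zeta_n}(\mu)=\infty\Big\}.
\]
These definitions involve the contact process only through the number $\beta$.

\begin{theorem}\label{thm_trace}
For $\mu,\mu'\in\cM$ we have $\nu_\mu=\nu_{\mu'}$ if and only if $\cS(\mu)=\cS(\mu')$ and $\mu=\mu'$ outside this set.
\end{theorem}

Let $\sigma$ be the uniform probability measure on $\partial\T$, which has finite energy because $b\beta>1$. A \emph{rotation} is an automorphism of $\T$ fixing $o$.

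\begin{corollary}\label{cor_radial}
The rotation invariant extremal invariant measures are the distinct measures $\nu_{a\sigma}$, $a\in[0,\infty]$. They run from $\delta_\emptyset$ at $a=0$ to the upper invariant measure at $a=\infty$.
\end{corollary}

\begin{remark}[Related ideas]
The form of the answer is modelled on the classification of positive solutions of $\Delta u=u^2$ by their fine trace, which was introduced by Dynkin and Kuznetsov \cite{DK98} and completed by Mselati \cite{Mse04}. That theory rests on the branching property and the resulting closed equation, neither of which the contact process has. The variables $Z_\mu$ are analogues of multiplicative cascades \cite{KP76}. We obtain measures of finite energy from a leftmost end, as in the proof in \cite{BPP95} of Lyons' capacity theorem \cite{Lyo92}. Passing from a bound with a universal constant to an identity by repeated subtraction is standard for Martin boundaries \cite{Anc78}, and our treatment of time dependence is suggested by \cite{KT85}.
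\end{remark}

\begin{remark}[Finite graphs]
Take finite $d$-regular graphs converging locally to $\T$ around a marked vertex, with arbitrary initial infections. Average the law of the process over time windows of diverging length. Every local limit point is invariant on $\T$, and so is a mixture of the $\nu_\mu$.
\end{remark}

Together with Theorem \ref{thm_known}, our results identify the invariant measures for every $\lambda\neq\lambda_2$. We do not treat $\lambda=\lambda_2$, since the strict inequality $b\beta^2<1$ is used at several points.

\subsection{Notation}

We use the graphical construction on $\T\times\mathbb R$, whose \emph{marks} are recoveries of rate $1$ at each vertex and arrows of rate $\lambda$ on each directed edge. A process is \emph{confined} to a subgraph if it uses only the marks of that subgraph. Constants $c,C\in(0,\infty)$ depend only on $d$ and $\lambda$ and may change from line to line.

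\begin{description}[labelsep=1.5em,itemsep=-0.2em]
\item[$|x-y|$, $|x|$, $S_n$] Graph distance, distance from $o$, and the sphere $\{|x|=n\}$.
\item[$\bar x$, $T_x$] The parent of $x$, and the subtree of $x$ and its descendants.
\item[$x<y$] A fixed lexicographic order on each sphere, and on $\partial\T$.
\item[$\xi^{A,s}$] The process started from $A$ at time $s$. We omit $s$ when it is $0$.
\item[$\eta^{x,s}$] The process started from $x$ at time $s$ and confined to $T_x$.
\item[$L_x(\xi)$] The total time for which $x$ is infected in $\xi$.
\item[$G(n)$] The mean $\e L_x(\xi^o)$ for $|x|=n$.
\end{description}

\section{Geometry of the weakly surviving infection}\label{sec_geometry}

We begin with two elementary bounds. Duality gives $\p(y\in\xi^x_t)^2\leq\p(x\in\xi^x_{2t})$, so
\begin{equation}\label{eq_decay}
\p(y\in\xi_t^x)\leq\min\big(\beta^{|x-y|},e^{-\gamma t}\big).
\end{equation}
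In particular a finite infection eventually leaves every finite set. Next, if the smallest subtree containing $x,y,y'$ has $\ell$ edges, then
\begin{equation}\label{eq_tripod}
\sum_z\beta^{|z-x|+|z-y|+|z-y'|}\leq C\beta^\ell .
\end{equation}
Indeed, if $z$ is at distance $j$ from this subtree and is attached at distance $i$ from its branch point, the exponent is $\ell+i+3j$, and $b\beta^3<1$.

Let $\Phi$ be an integrable function of the trajectory of a contact process, possibly confined, started from a finite set $A$. Say that $\Phi$ has \emph{influence} at most $\phi$ if the martingale $\e(\Phi\mid\xi_r,r\leq t)$ jumps by at most $\phi(z)$ whenever $z$ changes state. By additivity, $L_y$ has influence at most $G(|z-y|)$, and the indicator of visiting $y$ has influence at most $\beta^{|z-y|}$.

These martingales are purely discontinuous and jump only when the process does, so their covariance is the expected sum of the products of their jumps. The number of changes at $z$ is at most twice the number of recoveries there, which has mean $\e L_z$. Hence
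\begin{equation}\label{eq_cov}
\operatorname{Cov}(\Phi,\Phi')\leq2\sum_{a\in A}\sum_zG(|a-z|)\phi(z)\phi'(z)
\end{equation}
for square integrable $\Phi,\Phi'$. When $\Phi=\Phi'$, finiteness of the right side implies square integrability.

\begin{lemma}\label{lem_green}
We have $c\beta^n\leq p(n)\leq G(n)\leq C\beta^n$. Also $\p(\eta^x\text{ visits }y)\geq c\beta^{|x-y|}$ for $y\in T_x$.
\end{lemma}

\begin{proof}
Integrating \eqref{eq_decay} gives $G(n)\leq C(n+1)\beta^n$. The strong Markov property gives $G(m+n)\geq p(m)G(n)$, and in particular $G(n)\geq p(n)$. Summing over the arrows on one edge of the geodesic gives $G(m+n+1)\leq\lambda G(m)G(n)$. Thus $G(m+n)\leq CG(m)G(n)$, and Fekete's lemma yields $G(n)\geq c\beta^n$.

Let $|x|=n$. If $z$ is at distance $j$ from the geodesic $[o,x]$ and is attached at distance $k$ from $x$, then $G(|z|)\leq CG(j)G(n)/p(k)$. By \eqref{eq_cov},
\[
\operatorname{Var}L_x(\xi^o)\leq CG(n)\sum_{j,k\geq0}\frac{b^jG(j)G(j+k)^2}{p(k)}\leq CG(n),
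\]
because $p(k)$ and $G(k)$ are both $\beta^{k+o(k)}$. Therefore $\beta^n\geq p(n)\geq(\e L_x)^2/\e L_x^2\geq cG(n)$.

Finally, a path from $x$ to $y\in T_x$ stays in $T_x$ either throughout or after its last arrow from $\bar x$ to $x$. So $p(|x-y|)\leq(1+\lambda G(1))\p(\eta^x\text{ visits }y)$.
\end{proof}

Infections from different sources which reach the same distant vertex must have merged.

\begin{lemma}\label{lem_coalesce}
Let $A$ be finite. Almost surely, for all large $n$, all $x\in S_n$ and all $a\in A$, either $\xi^a$ never visits $T_x$ or $\xi^a_t\cap T_x=\xi_t^A\cap T_x$ for every $t$.
\end{lemma}

\begin{proof}
For distinct $a,a'\in A$, the BK inequality \cite{BG91} bounds the probability of disjoint infection paths from $a$ and $a'$ to $\{x\}\times\mathbb R$ by $\beta^{|a-x|+|a'-x|}$. This is summable in $x$ since $b\beta^2<1$, so there are no such paths once $|x|$ is large. If $\xi^a$ visits such an $x$, a path realising this visit meets every path from $a'$ to a point $(x,t)$. Hence $x\in\xi^a_t$ whenever $x\in\xi^{a'}_t$, and all infection enters $T_x$ through $x$.
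\end{proof}

Call $x\neq o$ \emph{$K$-tame} if $\xi^o$ visits $x$ and all times at which $x$ or $\bar x$ is infected lie in an interval of length $K$. At a tame vertex we will be able to cut the infection in two at bounded cost. An invariant measure could in principle be fed through exceptional ends, so we need tame vertices along \emph{every} end that the infection reaches.

\begin{proposition}\label{prop_tame}
There are constants $K,c_0>0$ such that almost surely, for all large $N$, every $y\in S_N$ visited by $\xi^o$ has at least $c_0N$ $K$-tame vertices on its geodesic from $o$.
\end{proposition}

\begin{proof}
It suffices to treat $N=m\ell$, where $\ell$ is a large constant. Fix $y\in S_N$ and let $\Gamma=[o,y]$.

We first bound the number $Q_t$ of arrows along $\Gamma$ fired from infected vertices by time $t$. Put $w(z)=\beta^{2\operatorname{dist}(z,\Gamma)}$, $w(A)=\sum_{z\in A}w(z)$ and $\Psi(A)=\e\int_0^\infty w(\xi^A_t)\,{\rm d}t$. By \eqref{eq_tripod}, a change at $z$ alters $\Psi$ by at most
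\[
\Psi(\{z\})\leq C\sum_{x\in\Gamma}\sum_{z'}\beta^{|z-z'|+2|z'-x|}\leq C\sqrt{w(z)}.
\]
So $\Psi(\xi_t)$ has drift $-w(\xi_t)$, bounded jumps and quadratic variation rate at most $Cw(\xi_t)$, while $Q$ has rate at most $2\lambda w(\xi_t)$. For a small constant $\epsilon$, the process $\exp(\epsilon\Psi(\xi_t)+\epsilon^2Q_t)$ is therefore a supermartingale. This gives a constant $C_1$, independent of $\ell$, with
\begin{equation}\label{eq_arrows}
\p(Q_\infty>C_1N)\leq C(2b)^{-N}.
\end{equation}

Split $\Gamma\setminus\{o\}$ into $m$ segments of $\ell$ consecutive vertices. The \emph{shadow} of a subset of $\Gamma$ consists of the vertices whose nearest point on $\Gamma$ lies in that subset. An \emph{entry} is an arrow counted by $Q$ which points into a segment from outside it. An entry at time $s$ can be given one of the following \emph{tasks}.
\begin{itemize}
\item Task $a\in\{1,\dots,\ell\}$ has as its region the shadow of the first $a$ vertices of the segment, counted from the entry, during $(s,s+H]$. It succeeds if a path in this region leads from the entry to the $a$th vertex. Its cost is $\beta^{a-1}$.
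\item Task $\infty$ has as its region the shadow of the segment during $(s,\infty)$. It succeeds if a path in this region leads from the entry to the segment at a time after $s+H$. Its cost is $\beta^{2\ell}$.
\end{itemize}
By \eqref{eq_decay} we can choose $H=H(\ell)$ so that, given the past, each task succeeds with probability at most its cost.

Number the entries chronologically. A \emph{list} is a finite set of numbers with a task for each. It is \emph{fulfilled} if those entries exist, their regions are disjoint and their tasks succeed. This has probability at most the product of the costs. To see why, attach to each task the martingale which equals $1$ until its entry, and afterwards equals the conditional probability of success divided by its value at the entry. Leave it equal to $1$ if its region meets that of an earlier task. These bounded martingales have no common jumps, so their product is a martingale, and Markov's inequality gives the claim.

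Set $K=3H$, suppose that $y$ is visited, and consider a segment with no $K$-tame vertex. We show that it has at most three successful tasks with disjoint regions and product of costs at most $\beta^{2\ell-4}$. This is clear if some entry succeeds in task $\infty$. Otherwise every infection in the segment comes from an entry in the preceding time $H$, and some entry, at time $s$ say, succeeds in task $\ell$.

Consider the entries at times outside $[s-H,s+H]$. Let $a$ and $a'$ be the largest tasks in which they succeed from the two sides of the segment, with value $0$ if there is no such entry. If $a+a'\leq\ell-2$, then two adjacent vertices are infected only during $[s-H,s+2H]$, and one of them is $K$-tame. So $a+a'\geq\ell-1$, and by decreasing $a,a'$ we may assume equality. The tasks $\ell,a,a'$, omitting any zero, are then as required.

Choose $\delta>0$ with $b\beta^{2(1-\delta)}<1$. There are at most $(C\ell^2)^{3m}$ lists of at most $3m$ numbers bounded by $C_1N$. With \eqref{eq_arrows}, the probability that $y$ is visited and fewer than $\delta m$ segments contain a $K$-tame vertex is at most
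\[
C(2b)^{-N}+\Big((C\ell^2)^3\beta^{(2\ell-4)(1-\delta)}\Big)^m.
\]
For large $\ell$ this is summable over $y\in S_{m\ell}$ and $m\geq1$. We conclude by Borel--Cantelli, with $c_0=\delta/(2\ell)$.
\end{proof}

We fix this $K$ and simply say \emph{tame}.

\section{Invariant measures and charges}\label{sec_charges}

\begin{remark}
The rest of the proof has three steps.
\begin{itemize}[leftmargin=*]
\item We encode a way of arriving from infinity by an additive functional of the dual process, called a charge. Charges can be subtracted, and by cutting at tame vertices they can be compared.
\item Comparing a charge with its time shifts shows that extremal invariant measures correspond to charges which do not depend on time.
\item In Section \ref{sec_boundary} we find, below any such charge, some $Z_\mu$ which is at least a fixed fraction of it. We subtract this and repeat.
\end{itemize}
\end{remark}

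\subsection{Charges}

A \emph{trajectory} is a right-continuous path of finite sets, defined from some time onwards, with finitely many jumps in bounded intervals. A \emph{run} is a random trajectory which almost surely agrees, from some time on, with one of the countably many processes $\xi^{A,k}$, where $A$ is finite and $k\in\mathbb Z$.

Since finite sets are eventually vacated, a process confined to a subgraph with finite boundary is a run, even if it starts at a random time. Finite unions of runs are runs, and if $\xi$ is a run then so is $\xi\cap T_x$.

\begin{definition}[Charge]
A \emph{charge} is a measurable function $Z$ from trajectories to $[0,\infty]$ with the following properties. It takes the same value on trajectories which eventually agree, it vanishes on the empty trajectory, and for every run $\xi$ and $n\geq1$,
\[
Z(\xi)=\sum_{x\in S_n}Z_x(\xi)\quad\text{a.s.},\qquad\text{where }Z_x(\xi):=Z(\xi\cap T_x).
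\]
Its shift is the charge $\theta_sZ(\xi)=Z(\xi_{\cdot-s})$. We call $Z$ \emph{steady} if $\theta_sZ=Z$ for all $s$, and \emph{diffuse} if $\max_{x\in S_n}Z_x\to0$ on $\{Z<\infty\}$.
\end{definition}

All relations between charges are meant almost surely on every run. It is enough to check them on the processes $\xi^{o,k}$, because $\{\xi^{o,k-1}_k=A\}$ has positive probability and is independent of the later marks. Countable sums of charges are charges. If $Y\leq Z$ then $Z-Y$, defined to be $\infty$ wherever $Z=\infty$, is also a charge.

By Lemma \ref{lem_coalesce}, for finite $A$ and all large $n$,
\begin{equation}\label{eq_cover}
Z(\xi^{A',k})=\sum_{x\in S_n}Z_x(\xi^{A,k})\,\one\{\xi^{A',k}\text{ visits }x\}\qquad\text{for all }A'\subset A.
\end{equation}
So on runs a charge is monotone and subadditive. By the same lemma it is additive on disjoint runs.

A charge and a run determine a random measure $\pi_Z$ on $\partial\T$ by
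\begin{equation}\label{eq_first}
\pi_Z(\partial_x)=(1-e^{-Z_x})\prod_{y\in S_{|x|},\,y<x}e^{-Z_y}.
\end{equation}
These values are consistent by telescoping, and the total mass is $1-e^{-Z}$. The measure is carried by ends $\zeta$ such that the run visits every $T_{\zeta_n}$. It can be thought of as the law of the leftmost end through which infection arrives.

\begin{proposition}\label{prop_to_measure}
If $Z$ is a steady charge, then $F(A)=\e e^{-Z(\xi^A)}$ is the avoidance function of an extremal invariant measure, and this measure determines $Z$.
\end{proposition}

\begin{proof}
Fix a finite $A$. Given the marks, take $n$ as in \eqref{eq_cover} and activate each $x\in S_n$ independently with probability $1-e^{-Z_x(\xi^A)}$. The set of $a\in A$ for which $\xi^a$ visits an active vertex avoids $A'\subset A$ with probability $F(A')$. These laws are consistent, so $F=\hat\nu$ for a unique $\nu$. By steadiness $F(\xi^A_t)=\e(e^{-Z(\xi^A)}\mid\xi^A_r,r\leq t)$. This gives \eqref{eq_dual}, and also $e^{-Z(\xi^A)}=\lim_tF(\xi^A_t)$.

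For the stationary process $(\omega_t)$ with marginal $\nu$, duality gives
\[
\p(\omega_0\cap A=\omega_t\cap A=\emptyset)=\e\exp\big(-Z(\xi^{A,0}\cup\xi^{A,t})\big).
\]
The two processes on the right can be coupled with an independent pair until they first share a vertex. By duality and \eqref{eq_decay}, the independent pair shares a vertex at time $t+s$ with probability at most $|A|^2e^{-\gamma(t+2s)}$. Once it does, it continues to do so for mean time at least $1/2$. So the probability of ever meeting tends to $0$ as $t\to\infty$, and the display tends to $F(A)^2$.

The time averages of $\one\{\omega_t\cap A=\emptyset\}$ therefore converge in $L^2$ to $F(A)$. The same then holds under any invariant probability measure $\nu'\leq2\nu$, which forces $\nu'=\nu$.
\end{proof}

\subsection{Comparison}

The strength of a charge at a vertex is measured by
\[
u^Z_x(t)=\e\big(1-e^{-Z(\eta^{x,t})}\big),\qquad
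v^Z_x(t)=\e\Big(\big(1-e^{-Z(\eta^{x,t})}\big)e^{-\lambda L_x(\eta^{x,t})}\Big).
\]
The extra factor in $v$ is the conditional probability that $\eta^{x,t}$ sends no arrow to $\bar x$. Asking that nothing happens at $x$ for time $s\geq0$ gives
\begin{equation}\label{eq_wait}
v_x^Z(t+s)\leq e^{(1+\lambda d)s}v_x^Z(t).
\end{equation}

The next result is the centre of the argument. It turns an inequality between these numbers into an almost sure inequality between charges.

\begin{proposition}\label{prop_compare}
There is a constant $C_0$ with the following property. Let $Y,Z$ be charges such that $v^Y_x(t)\leq Mv^Z_x(t)$ for all $t$ and all $x$ outside a finite set. Suppose also that either
\begin{enumerate}[label=(\alph*)]
\item $Z$ is diffuse, or
\item the same inequalities hold for $\epsilon Y,\epsilon Z$ for every $\epsilon\in(0,1)$.
\end{enumerate}
Then $Y\leq C_0MZ$.
\end{proposition}

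\begin{proof}
Let $\xi=\xi^{o,k}$, and evaluate charges on $\xi$ unless another run is shown. Let $\Phi\geq0$ be a bounded function of the marks in a ball around $o$. Take $n$ large and $x\in S_n$.

Let $\xi^-$ be the process from $(o,k)$ confined to $\T\setminus T_x$. The first infection time $\tau$ of $x$ is the first arrow from $\bar x$ to $x$ at which $\bar x\in\xi^-$. Define
\[
O_x=\{\tau<\infty,\ \bar x\notin\xi^-_t\text{ for all }t>\tau+K\},\qquad
w_x=\e\big(\Phi\, e^{-Z(\xi^-)}v^Z_x(\tau);O_x\big).
\]
Given $\tau$ and the marks in $\T\setminus T_x$, the following are independent with their original laws: the marks in $T_x$, the arrows from $x$ to $\bar x$, and the arrows from $\bar x$ to $x$ after $\tau$.

If $x$ is tame then $O_x$ holds. Moreover $\xi\cap T_x$ is then a union of processes $\eta^{x,s}$, where $s\in[\tau,\tau+K]$ is the time of an arrow from $\bar x$ to $x$ and $L_x(\eta^{x,s})\leq K$. Using $Z\geq Z(\xi^-)$, subadditivity of $Y$ and \eqref{eq_wait},
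\begin{equation}\label{eq_cut_upper}
\begin{split}
\e\big(\Phi e^{-Z}(1-e^{-Y_x});x\text{ tame}\big)
&\leq e^{\lambda K}\e\bigg(\Phi e^{-Z(\xi^-)}\Big(v^Y_x(\tau)+\lambda\int_\tau^{\tau+K}v^Y_x(s)\,{\rm d}s\Big);O_x\bigg)\\
&\leq CMw_x .
\end{split}
\end{equation}

In the other direction, suppose that $O_x$ holds, that there is no arrow from $\bar x$ to $x$ in $(\tau,\tau+K]$, and that $\eta^{x,\tau}$ sends no arrow to $\bar x$. Then $\xi=\xi^-\cup\eta^{x,\tau}$. Consequently
\begin{equation}\label{eq_cut_lower}
e^{-\lambda K}w_x\leq\e\Big(\Phi(1-e^{-Z_x})\prod_{y\in S_n\setminus\{x\}}e^{-Z_y}\Big)\leq\e\big(\Phi\,\pi_Z(\partial_x)\big).
\end{equation}

Combine \eqref{eq_cut_upper} and \eqref{eq_cut_lower}, use $\pi_Y(\partial_x)\leq1-e^{-Y_x}$, and sum over $x\in S_n$:
\[
\e\big(\Phi e^{-Z}\pi_Y\{\zeta:\zeta_n\text{ is tame}\}\big)\leq CM\,\e\big(\Phi(1-e^{-Z})\big).
\]
Now average over $n\leq N$ and let $N\to\infty$. By Proposition \ref{prop_tame} and Fatou's lemma, the lower limit of the left side is at least $c_0\e(\Phi e^{-Z}(1-e^{-Y}))$. As the ball and $\Phi$ were arbitrary,
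\begin{equation}\label{eq_pointwise}
1-e^{-Y}\leq C_0M(e^Z-1)
\end{equation}
almost surely on $\xi$, and hence on every run.

In case (a), apply \eqref{eq_pointwise} to each $\xi\cap T_x$ with $x\in S_n$. On $\{Z<\infty\}$ this gives $Y_x\leq(1+o(1))C_0MZ_x$ uniformly in $x$ as $n\to\infty$, and we sum over $x$. In case (b), apply \eqref{eq_pointwise} to $\epsilon Y,\epsilon Z$, divide by $\epsilon$ and let $\epsilon\to0$.
\end{proof}

\subsection{Removing the dependence on time}

\begin{lemma}\label{lem_convex}
Let $Z$ be a charge and $s>0$. On $\{Z<\infty\}$ the sequence $(\theta_{js}Z)_{j\geq0}$ is almost surely finite and convex.
\end{lemma}

\begin{proof}
We have $v_x^{\theta_sY}(t)=v_x^Y(t+s)$. So \eqref{eq_wait} and Proposition \ref{prop_compare}(b) give $R=R(s)$ such that $\theta_sY\leq RY$ for \emph{every} charge $Y$. Thus $DY=Y-R^{-1}\theta_sY$ is again a charge. On $\{Z<\infty\}$ the numbers $a_j=R^{-j}\theta_{js}Z$ are finite, and
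\[
\sum_{i=0}^k(-1)^i\binom kia_{j+i}=R^{-j}\theta_{js}D^kZ\geq0\qquad(j,k\geq0).
\]
By Hausdorff's moment theorem $a_j=\int_{[0,1]}r^j\,m({\rm d}r)$ for a finite measure $m$. Hence $\theta_{js}Z=\int(Rr)^jm({\rm d}r)$ is convex in $j$.
\end{proof}

\begin{proposition}\label{prop_to_charge}
Every extremal invariant measure $\nu$ has $\hat\nu(A)=\e e^{-Z(\xi^A)}$ for a steady charge $Z$.
\end{proposition}

\begin{proof}
Let $(\omega_t)_{t\in\mathbb R}$ be a stationary contact process with marginal $\nu$, independent of our marks, and let $\mathcal T$ be its tail $\sigma$-field at time $-\infty$. By duality and backward martingale convergence,
\[
F(A,t):=\p(\omega_{-t}\cap A=\emptyset\mid\mathcal T)=\lim_{k\to\infty}\p\big(\xi^{A,t}_k\cap\omega_{-k}=\emptyset\mid\omega\big).
\]
The expressions on the right are $C|A|$-Lipschitz in $t$, so almost surely the limit exists for all finite $A$ and all $t$ together. The random function $F$ is stationary in $t$ and has mean $\hat\nu$.

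Fix such an $\omega$. For $\xi=\xi^{A,s}$, the process $F(\xi_t,t)$ is a bounded martingale. Define $Z(\xi)=-\log\limsup_kF(\xi_k,k)$, so that $F(A,s)=\e(e^{-Z(\xi^{A,s})}\mid\omega)$. Let $\varepsilon(A)$ be the probability that $\xi^A$ ever visits $\{|x|\leq n\}$. If it does not, it is the union of the independent processes confined to the trees $T_x$, $x\in S_n$. Therefore
\[
\Big|F(A,t)-\prod_{x\in S_n}F(A\cap T_x,t)\Big|\leq(1+|S_n|)\varepsilon(A).
\]
Since $\varepsilon(\xi_t)\to0$ in probability, $Z$ is a charge.

Now let $\omega$ be random again, and fix $A$, $t$ and $s>0$. With $\xi=\xi^{A,t}$, the sequence
\[
\theta_{js}Z(\xi)=-\log\lim_{r\to\infty}F(\xi_r,r+js),\qquad j\in\mathbb Z,
\]
is stationary. By Lemma \ref{lem_convex} a finite term is followed by finite terms, so almost surely either all terms are infinite or all are finite. In the second case the sequence is convex. Its increments are then monotone and stationary, hence constant, and stationarity forces this constant to be $0$.

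It follows that $F(A,t)$ almost surely does not depend on $t$. By \eqref{eq_dual} it is the avoidance function of a random invariant measure with mean $\nu$. Extremality gives $F=\hat\nu$ almost surely, and the corresponding $Z$ is steady.
\end{proof}

\section{Representation on the boundary}\label{sec_boundary}

\subsection{Estimates for steady charges}

In this subsection $Z$ is steady, so $u_x=u^Z_x(t)$ and $v_x=v_x^Z(t)$ do not depend on $t$. Let $\xi$ be a process, possibly confined, started from one vertex $a\notin T_y$. Subadditivity over the arrows by which it enters $T_y$ gives
\begin{equation}\label{eq_entry}
\e\big(1-e^{-Z_y(\xi)}\big)\leq\lambda G(|a-\bar y|)u_y\leq C\beta^{|a-y|}u_y .
\end{equation}
Also $u_{\bar y}\geq\frac\lambda{1+\lambda}u_y$, by asking that $\bar y$ infects $y$ before recovering.

\begin{lemma}\label{lem_joint}
Let $x\neq o$ and let $x=x_0,\dots,x_n=y$ be a geodesic in $T_x$. If $\Phi$ is $L_y(\eta^x)$ or $\one\{\eta^x\text{ visits }y\}$, then
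\[
\e\big(\Phi\,(1-e^{-Z(\eta^x)})\big)\leq C\beta^n\sum_{k=0}^nu_{x_k}.
\]
In particular $v_x\leq u_x\leq Cv_x$.
\end{lemma}

\begin{proof}
Let $f(z)$ be the mean of $1-e^{-Z}$ for the process started from $z$ and confined to $T_x$. By monotonicity and subadditivity, $1-e^{-Z(\eta^x)}$ has influence at most $f$. So \eqref{eq_cov} bounds the left side by
\[
C\beta^n\sum_{z\in T_x}\beta^{2\operatorname{dist}(z,[x,y])}f(z),
\]
where the term $z=x$ absorbs the product of the means.

Each $\eta^{x_k}$ survives with the same positive probability, because $\xi^o$ can survive and is eventually a finite union of such confined processes. On survival $\eta^{x_k}$ reaches depth $j$ below $x_k$, and the first vertex hit at that depth is uniform by symmetry. By the strong Markov property, the sum of $f$ over these $b^j$ vertices is at most $Cb^jf(x_k)$. Since $b\beta^2<1$, the display is at most $C\beta^n\sum_kf(x_k)$.

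Applying \eqref{eq_entry} to the subtrees hanging off the geodesic gives $f(x_k)\leq C\sum_i\beta^{|k-i|}u_{x_i}$, which proves the first claim. For the second, take $n=0$. Under the law weighted by $(1-e^{-Z})/u_x$, the variable $L_x$ has mean at most $C$, and we apply Jensen's inequality.
\end{proof}

The next lemma says that an infection travelling along a geodesic is unlikely to miss all the charge in the side branches.

\begin{lemma}\label{lem_screen}
Let $x=x_0,\dots,x_n=y$ be a geodesic in $T_x$, where $x=o$ is allowed. For each $k$ in a set $I\subset\{0,\dots,n-1\}$, let $z_k\neq x_{k+1}$ be a child of $x_k$. If $\Phi$ is $\one\{\eta^x\text{ visits }y\}$ or $1-e^{-Z_y(\eta^x)}$, then
\[
\e\Big(\Phi\prod_{k\in I}e^{-Z_{z_k}(\eta^x)}\Big)\leq\e(\Phi)\exp\Big(-c\sum_{k\in I}u_{z_k}\Big).
\]
\end{lemma}

\begin{proof}
Let $\tau_k$ be the time at which $\eta^x$ first visits $x_k$. It is finite whenever $\Phi>0$. Let $U_k$ be the value of $e^{-Z}$ on the process started from $(x_k,\tau_k)$ and confined to $\{x_k\}\cup T_{z_k}$, with $U_k=1$ if $\tau_k=\infty$. Then $e^{-Z_{z_k}(\eta^x)}\leq U_k$.

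Let $\cG_k$ be generated by all marks except those inside $T_{x_k}$. Both $\tau_k$ and the $U_j$ with $j<k$ are $\cG_k$-measurable. On $\{\tau_k<\infty\}$ we have
\[
\e(\Phi U_k\mid\cG_k)\leq\e(\Phi\mid\cG_k)\,\e(U_k\mid\cG_k)\leq\e(\Phi\mid\cG_k)\Big(1-\frac{\lambda u_{z_k}}{1+\lambda}\Big).
\]
The first inequality is that of Harris. To justify it, condition also on all marks after an integer time $t>\tau_k$. By \eqref{eq_cover}, $\Phi$ is then increasing and $U_k$ decreasing in the remaining marks, in the usual order. Let $t\to\infty$, using backward martingale convergence and Kolmogorov's zero--one law.

We finish by removing the factors $U_k$ in decreasing order of $k$.
\end{proof}

\subsection{The charges \texorpdfstring{$Z_\mu$}{Z}}

We first construct $Z_\mu$ along a subsequence. Put
\[
h_n(A,\zeta)=\frac{\p(\xi^A\text{ visits }\zeta_n)}{p(n)},\qquad
g(z,\zeta)=\lim_{n\to\infty}\beta^{|z-\zeta_n|-n},\qquad
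g_\mu(z)=\int g(z,\zeta)\mu({\rm d}\zeta).
\]
The limit defining $g$ is increasing, so $h_n(A,\zeta)\leq C\sum_{a\in A}g(a,\zeta)$. If $A\subset\{|x|\leq r\}$ and $n>r$, then by symmetry $h_n(A,\zeta)$ depends on $\zeta$ only through $\zeta_r$. So any sequence of integers tending to infinity has a subsequence along which $h_n(A,\zeta)\to h(A,\zeta)$ for all $A$ and $\zeta$. Fix such a subsequence for now.

Let $\mu$ have finite energy and write $h_\mu(A)=\int h(A,\zeta)\mu({\rm d}\zeta)$. Every $Y_n^\mu$ has influence at most $Cg_\mu$. If $\mu$ is carried by $\partial_x$, where $x=o$ is allowed, then \eqref{eq_tripod} gives
\begin{equation}\label{eq_energy}
\sum_z\beta^{|x-z|}g_\mu(z)^2\leq C\beta^{-|x|}\cE(\mu).
\end{equation}
By \eqref{eq_cov}, $Y_n=Y^\mu_n(\xi^A)$ is bounded in $L^2$. Let $\cF_t$ be the filtration of $\xi^A$. Counting only the jumps after time $t$ in \eqref{eq_cov}, dominated convergence gives
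\[
\lim_{t\to\infty}\sup_n\big\|Y_n-\e(Y_n\mid\cF_t)\big\|_2=0.
\]
For fixed $t$ we have $\e(Y_n\mid\cF_t)\to h_\mu(\xi^A_t)$ almost surely along the subsequence, as only finitely many vertices are visited by time $t$. So $Y_n$ converges along the subsequence in probability and in $L^1$, and $h_\mu(\xi_t^A)$ is a martingale with the same limit.

Define $Z_\mu(\xi)=\limsup_kh_\mu(\xi_k)$. On every run this is the limit in probability of $Y_n^\mu$. Hence $Z_\mu$ is a steady charge, it is linear in $\mu$, and $Z_\mu(\xi\cap T_x)=Z_{\mu|_{\partial_x}}(\xi)$. We have $\e Z_\mu(\xi^o)=\mu(\partial\T)$. By Lemma \ref{lem_green}, \eqref{eq_cov} and \eqref{eq_energy},
\begin{equation}\label{eq_moments}
c\beta^{-|x|}\mu(\partial_x)\leq\e Z_\mu(\eta^x)\leq C\beta^{-|x|}\mu(\partial_x),\qquad
\e Z_\mu(\eta^x)^2\leq C\beta^{-|x|}\cE(\mu|_{\partial_x}).
\end{equation}
It is diffuse, because $\e\sum_{x\in S_n}Z_\mu(\xi^o\cap T_x)^2\leq C\sum_{x\in S_n}\cE(\mu|_{\partial_x})\to0$.

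Since $\cE^{1/2}$ is a norm, countably many members of $\cM$ have densities, with values in $[0,\infty]$, with respect to a common measure of finite energy. Suppose $\mu_k\uparrow\mu$ and $\rho\leq\mu$, with $\mu_k$ and $\rho$ of finite energy. Then $\rho\wedge\mu_k\uparrow\rho$, and the first moment shows that $Z_\rho\leq\lim_kZ_{\mu_k}$. So $Z_\mu$ is well defined on $\cM$ and is countably additive in $\mu$. It is a steady charge, and it is diffuse by dominated convergence.

\begin{lemma}\label{lem_dominate}
Let $Z$ be steady and let $\mu$ have finite energy. If $\mu(\partial_x)\leq M\beta^{|x|}u^Z_x$ for all but finitely many $x$, then $Z_\mu\leq CMZ$.
\end{lemma}

\begin{proof}
For $\epsilon\in(0,1]$, we use \eqref{eq_moments}, Lemma \ref{lem_joint} and concavity to get
\[
v_x^{\epsilon Z_\mu}\leq\epsilon\,\e Z_\mu(\eta^x)\leq CM\epsilon v_x^Z\leq CMv_x^{\epsilon Z}.
\]
Apply Proposition \ref{prop_compare}(b).
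\end{proof}

\begin{lemma}\label{lem_radial}
Every rotation invariant steady charge $Z$ equals $Z_{a\sigma}$ for some $a\in[0,\infty]$.
\end{lemma}

\begin{proof}
Let $a$ be the largest element of $[0,\infty]$ with $Z_{a\sigma}\leq Z$. Suppose that $a<\infty$ and that $W=Z-Z_{a\sigma}$ is not zero. By \eqref{eq_entry} and symmetry,
\[
0<\e\big(1-e^{-W(\xi^o)}\big)\leq C(b\beta)^{|x|}u^W_x\qquad(x\neq o).
\]
Lemma \ref{lem_dominate} then gives $\epsilon Z_\sigma\leq W$ for some $\epsilon>0$, contradicting the choice of $a$.

If $a=\infty$, then \eqref{eq_moments} and the second moment inequality give $u_x^{Z_{\infty\sigma}}=\p(Z_\sigma(\eta^x)>0)\geq c$. By Lemma \ref{lem_joint} and Proposition \ref{prop_compare}(a), $Z\leq CZ_{\infty\sigma}=Z_{\infty\sigma}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_limit}]
It remains to show that $h$ does not depend on the subsequence. Let another subsequence give $h'$ and $Z'_\mu$. Lemma \ref{lem_radial} and $\e Z'_\sigma(\xi^o)=1$ imply $Z'_\sigma=Z_\sigma$. Taking means on the run $\xi^A\cap T_x$, we see that $h(A,\cdot)$ and $h'(A,\cdot)$ have the same $\sigma$-integral over every $\partial_x$. Both are locally constant, so they are equal.
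\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_radial}]
The charge of an extremal invariant measure $\nu$ is $-\log\lim_t\hat\nu(\xi_t)$, so it is rotation invariant exactly when $\nu$ is. Now apply Lemma \ref{lem_radial}, noting that the charges $Z_{a\sigma}$ are distinct. The charge of the upper invariant measure is $\infty$ on survival and $0$ otherwise, so it has $a=\infty$.
\end{proof}

\subsection{Finding the boundary measure}

\begin{lemma}\label{lem_leftmost}
Let $Z$ be steady and $x\neq o$. Evaluate \eqref{eq_first} on $\eta^x$ and put $\mu_x=\beta^{|x|}\e\pi_Z$. Then
\[
\mu_x(\partial_x)=\beta^{|x|}u_x,\qquad
\mu_x(\partial_y)\leq C\beta^{|y|}u_y\quad(y\in T_x),\qquad
\cE(\mu_x)\leq C\mu_x(\partial_x).
\]
In particular $\kappa_x(\mu_x)\geq cu_x$.
\end{lemma}

\begin{proof}
The first claim is the total mass of $\pi_Z$, and the second follows from \eqref{eq_entry}. The second also shows that $\mu_x$ has no atoms.

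Fix $\zeta\in\partial_x$. For $k\geq|x|$, let $a_k\in[0,1]$ be the largest $u_z$ among the children $z<\zeta_{k+1}$ of $\zeta_k$, or $0$ if there are none. By Lemma \ref{lem_screen} and \eqref{eq_entry}, each such child has
\[
\mu_x(\partial_z)\leq C\beta^ka_k\exp\Big(-c\sum_{|x|\leq j<k}a_j\Big).
\]
Therefore
\[
\int_{\zeta'<\zeta}\beta^{-|\zeta\wedge\zeta'|}\mu_x({\rm d}\zeta')\leq C\sum_{k\geq|x|}a_k\exp\Big(-c\sum_{|x|\leq j<k}a_j\Big)\leq C .
\]
Integrating over $\zeta$ bounds the energy. A constant multiple of $\mu_x$ is then admissible in the definition of $\kappa_x(\mu_x)$.
\end{proof}

\begin{lemma}\label{lem_capacity}
For $\mu\in\cM$ and $x\neq o$ we have $c\kappa_x(\mu)\leq u_x^{Z_\mu}\leq C\kappa_x(\mu)$.
\end{lemma}

\begin{proof}
Let $\rho$ be admissible for $\kappa_x(\mu)$ and put $m=\beta^{-|x|}\rho(\partial_x)$. By \eqref{eq_moments}, $X=Z_\rho(\eta^x)$ has $\e X\geq cm$ and $\e X^2\leq Cm$. For a small constant $\epsilon$ this gives $u_x^{Z_\mu}\geq\e(\epsilon X-\epsilon^2X^2)\geq cm$.

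For the upper bound we may assume, by monotone convergence, that $\mu$ has finite energy. Take $\mu_x$ from Lemma \ref{lem_leftmost} with $Z=Z_\mu$. For $y\in T_x$, \eqref{eq_moments} gives
\[
\mu_x(\partial_y)\leq\beta^{|x|}\e Z_{\mu|_{\partial_y}}(\eta^x)\leq C\mu(\partial_y).
\]
So a constant multiple of $\mu_x$ is admissible for $\kappa_x(\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
By Propositions \ref{prop_to_measure} and \ref{prop_to_charge}, we must show that every steady charge $Z$ is $Z_\mu$ for some $\mu\in\cM$. We first find $\mu^*\in\cM$ with
\begin{equation}\label{eq_sandwich}
cZ\leq Z_{\mu^*}\leq CZ,
\end{equation}
where the constants do not depend on $Z$.

Take the measures $\mu_x$ of Lemma \ref{lem_leftmost}. By Lemma \ref{lem_dominate} there is a constant $C_2$ with $Z_{\mu_x}\leq C_2Z$ for all $x\neq o$. This property is preserved by taking the maximum of two measures $\rho,\rho'$ of finite energy. Indeed, additivity over subtrees gives
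\[
Z_{\rho|_B}+Z_{\rho'|_{B^c}}\leq C_2Z
\]
whenever $B$ is a finite union of sets $\partial_y$. The first moment extends this to all Borel sets $B$, and we take $B$ from the Hahn decomposition of $\rho-\rho'$.

Thus $\mu^*=\sup_x\mu_x$ is an increasing limit of measures of finite energy, belongs to $\cM$, and has $Z_{\mu^*}\leq C_2Z$. By Lemmas \ref{lem_leftmost}, \ref{lem_capacity} and \ref{lem_joint},
\[
v_x^Z\leq u_x^Z\leq C\kappa_x(\mu^*)\leq Cv_x^{Z_{\mu^*}}\qquad(x\neq o).
\]
Since $Z_{\mu^*}$ is diffuse, Proposition \ref{prop_compare}(a) completes the proof of \eqref{eq_sandwich}.

After rescaling, there is a constant $\delta>0$ such that every steady charge $W$ has some $\rho\in\cM$ with $\delta W\leq Z_\rho\leq W$. Start from $W_0=Z$, choose $\rho_k$ in this way for $W_k$, and put $W_{k+1}=W_k-Z_{\rho_k}$. On $\{Z<\infty\}$ we have $W_k\leq(1-\delta)^kZ\to0$. On $\{Z=\infty\}$ we already have $Z_{\rho_0}=\infty$. Hence $Z=Z_\mu$ for $\mu=\sum_k\rho_k\in\cM$.
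\end{proof}

\subsection{When two intensities give the same measure}

\begin{lemma}\label{lem_singular}
Let $Z=Z_\mu$ with $\mu\in\cM$, and let $\rho$ have finite energy. Then $\e\big(Z_\rho(\xi^o)e^{-Z(\xi^o)}\big)=0$ if and only if $\rho$ is carried by $\cS(\mu)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem_capacity}, $\cS(\mu)=\{\zeta:\sum_nu_{\zeta_n}=\infty\}$.

For an end $\zeta$, let $a_k$ be the largest $u_z$ among the children $z\neq\zeta_{k+1}$ of $\zeta_k$. Apply \eqref{eq_entry} to the subtrees hanging off the geodesic from $\zeta_j$ to $\zeta_n$ and let $n\to\infty$. This gives $u_{\zeta_j}\leq C\sum_{k\geq j}\beta^{k-j}a_k$, so $\sum_ka_k=\infty$ on $\cS(\mu)$. If $\rho$ is carried by $\cS(\mu)$, Lemma \ref{lem_screen} gives
\[
\e\big(Y_n^\rho(\xi^o)e^{-Z(\xi^o)}\big)\leq\int\exp\Big(-c\sum_{k<n}a_k\Big)\rho({\rm d}\zeta)\to0 .
\]

Suppose instead that $\rho$ is not carried by $\cS(\mu)$, and let $\epsilon$ be a small constant. For some $x\neq o$, the restriction $\rho'$ of $\rho$ to $\{\zeta\in\partial_x:\sum_{n\geq|x|}u_{\zeta_n}\leq\epsilon\}$ is nonzero. For ends in this set, Lemmas \ref{lem_green} and \ref{lem_joint} give
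\[
\e\big(e^{-Z(\eta^x)};\eta^x\text{ visits }\zeta_n\big)\geq(c-C\epsilon)\beta^{n-|x|}.
\]
Integrating against $\rho'/p(n)$ shows that $\{Z_\rho>0,\,Z<\infty\}$ has positive probability on the run $\eta^x$. It therefore has positive probability on $\xi^o$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_trace}]
By Proposition \ref{prop_to_measure}, $\nu_\mu=\nu_{\mu'}$ is equivalent to $Z_\mu=Z_{\mu'}$.

Suppose that $\cS(\mu)=\cS(\mu')=\cS$ and that the measures agree outside $\cS$. On $\{Z_\mu<\infty\}$, Lemma \ref{lem_singular} gives $Z_{\mu'|_\cS}=0$. Hence $Z_{\mu'}\leq Z_\mu$, and the reverse inequality follows by symmetry.

Conversely, suppose that $Z_\mu=Z_{\mu'}=Z$. Lemma \ref{lem_capacity} gives $\cS(\mu)=\cS(\mu')=\cS$. Evaluating on $\xi^o$, the finite measures
\[
B\mapsto\e\big(Z_{\mu|_B}e^{-Z};Z<\infty\big),\qquad B\mapsto\e\big(Z_{\mu'|_B}e^{-Z};Z<\infty\big)
\]
agree on every $\partial_x$, and so on all Borel sets. Write $\mu=f\rho_0$ and $\mu'=f'\rho_0$ with $\rho_0$ of finite energy. Put $B=\{f>f'\}\setminus\cS$ and $\rho=\min(1,f-f')\rho_0|_B$. Then $\mu'|_B+\rho\leq\mu|_B$, so $\e(Z_\rho e^{-Z})=0$. By Lemma \ref{lem_singular} we get $\rho=0$. Thus $\mu\leq\mu'$ outside $\cS$, and by symmetry they are equal there.
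\end{proof}

\end{document}
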